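\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bS{\mathbb{S}}
\def\bT{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\fm{\mathfrak{m}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\vd}{\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rm}{\operatorname{Rm}}

\title{Harmonic spheres force blow-up of wave maps \\ in three and more space dimensions}
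\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that wave maps from $\bR^{1+d}$, $d\geq 3$, into a closed Riemannian manifold can blow up
in finite time as soon as the target contains a harmonic two-sphere. This covers every metric
on every closed manifold whose universal cover is not contractible. We assume no symmetry or genericity
of the target, and no stability or nondegeneracy of the sphere. The initial data are constant outside
a compact set and have any prescribed finite number of derivatives. The singularity is formed
by a branched cover of the given sphere, concentrating at a scale which depends on two null coordinates.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Wave maps into a general target}
Let $N$ be a closed Riemannian manifold, embedded isometrically in $\bR^M$.
We study the Cauchy problem for wave maps from $\bR^{1+d}$ to $N$:
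\begin{equation}\label{eq:wm}
  \cT(\phi):=D^\alpha\partial_\alpha\phi=0,\qquad (\phi,\partial_t\phi)|_{t=0}=(\phi_0,\phi_1).
\end{equation}
Indices are raised with the metric $\fm=-\vd t^2+|\vd x|^2$, and $D$ is the pull-back of the
Levi-Civita connection. The energy $\frac12\int(|\partial_t\phi|^2+|\partial_x\phi|^2)\,\vd x$ is conserved.
Replacing $\phi(t,x)$ by $\phi(t/a,x/a)$ multiplies it by $a^{d-2}$, so the problem is critical for $d=2$
and supercritical for $d\geq3$.

We call the data \emph{localized} if $\phi_0$ is constant and $\phi_1=0$ outside a compact set.
Localized data of class $H^\ell\times H^{\ell-1}$, with $\ell>\frac d2+1$, generate a unique solution
on a maximal interval $[0,T_+)$, see Appendix~\ref{sec:cauchy}. The solution \emph{blows up} if $T_+<+\infty$.

A basic problem is to read from the geometry of $N$ whether blow-up occurs.
By a \emph{harmonic sphere} we mean a nonconstant harmonic map $\omega:\bS^2=\bC\cup\{\infty\}\to N$.
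For $d=2$, Sterbenz and Tataru \cite{StTa} proved that there is no blow-up unless $N$ contains a harmonic sphere.
The converse is conjectured, see \cite{Col}. For the round two-sphere it was established
by Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RoSt},
and Rapha\"el and Rodnianski \cite{RaRo}.

The most general result is due to Colbrook \cite{Col}. He obtains blow-up from smooth data for $d=2$
whenever $N$ contains an immersed harmonic sphere such that, in some stereographic chart, the $L^2$ kernel
of the Jacobi operator is spanned by the two translations. He deduces the conjecture for $\dim N\leq3$,
and for a residual set of metrics when $\dim N\geq4$. The case of an arbitrary metric is left open there.
The difficulty is that the harmonic spheres of $N$ may have branch points and many non-integrable Jacobi fields.

By finite speed of propagation, blow-up for $d=2$ implies blow-up for every $d\geq3$.
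The other known examples for $d\geq3$ have rotationally symmetric targets. They include the self-similar solutions
of Shatah \cite{Sh} and of Cazenave, Shatah and Tahvildar-Zadeh \cite{CST},
those for perturbed spheres \cite{DSW} and for negatively curved targets \cite{DoGl,Wei},
and the type II solutions of Ghoul, Ibrahim and Nguyen \cite{GIN}.
To our knowledge, there was no space dimension in which a harmonic sphere was known to imply blow-up
for every metric. We prove this implication for all $d\geq3$, in every Sobolev class.

\begin{mainthm}\label{thm:main}
Let $N$ be a closed Riemannian manifold containing a harmonic sphere. For every $d\geq3$
and every integer $\ell>\frac d2+1$ there exist localized data $(\phi_0,\phi_1)\in C^\ell\times C^{\ell-1}$
such that the solution of \eqref{eq:wm} blows up in finite time.
\end{mainthm}

Sacks and Uhlenbeck \cite[Theorem 5.8]{SaUh} showed that a closed Riemannian manifold
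contains a harmonic sphere if its universal cover is not contractible. Hence global regularity restricts the topology of the target.

\begin{corollary}
Let $d\geq3$ and let $\ell>\frac d2+1$ be an integer. If all localized data of class $H^\ell\times H^{\ell-1}$
generate global wave maps into $N$, then $\pi_j(N)=0$ for all $j\geq2$.
\end{corollary}

Theorem~\ref{thm:main} follows from a construction in a light cone of $\bR^{1+3}$.
We reverse time, so that the singularity lies at the origin.

\begin{mainthm}\label{thm:cone}
For every integer $\ell\geq2$ there exists $k_0$ with the following property. Let $\omega$ be a harmonic sphere
in $N$ and let $k\geq k_0$ be an integer. Then there exist $t_0,C>0$ and a wave map $\phi$ of class $C^\ell$ on
$\{0<t\leq t_0,\ |x|\leq t\}\subset\bR^{1+3}$ such that
\begin{equation}\label{eq:profile}
  \bigg|\phi(t,x)-\omega\bigg(\Big(\frac{x_1+ix_2}{t-x_3+(t+x_3)^2}\Big)^k\bigg)\bigg|\leq Ct .
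\end{equation}
\end{mainthm}

\begin{remark}
We do not obtain $C^\infty$ data, because $k_0$ grows with $\ell$. The case $d=2$ of the conjecture also remains open;
Subsection~\ref{ssec:formal} explains how we use the third space variable.
\end{remark}
\begin{remark}
Estimate \eqref{eq:profile} gives $\phi(t,5t^2y,t-t^2)\to\omega(y^k)$ as $t\to0$, locally uniformly in $y\in\bC$.
Hence $\sup_{|x|\leq t}|\partial_x\phi(t,x)|\gtrsim t^{-2}$ for small $t$, which is faster than the self-similar rate.
\end{remark}
\begin{remark}
By scaling, the energy in Theorem~\ref{thm:main} can be taken arbitrarily small.
\end{remark}

We now describe the proof. As in \cite{Merle,KST,Jen}, we write down an approximate solution
and correct it starting from the singular time.

The approximate solution is $\omega(y^k)$, where $y$ is a complex function on a part of Minkowski space
whose composition with any harmonic map of the plane is a wave map. Such functions are the harmonic morphisms
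of Fuglede \cite{Fug}. Their relation to shear-free families of light rays is due to Baird and Wood \cite{BaWo},
and our $y$ comes from coordinates of Newman--Unti type \cite{NeUn}. The only error is produced by a cut-off
in the tail of $\omega(y^k)$. It vanishes at the singularity to an order proportional to $k$.
The fast decay of maps of high degree was already exploited in \cite{RoSt}.

It then suffices to invert the linearized operator with a polynomial loss whose exponent \emph{does not depend on $k$}.
We use a multiplier which is the sum of a translation and a virial term following the bubble,
and which is localized near the bubble. Mixed energy-virial functionals of this kind were introduced by
Rapha\"el and Szeftel \cite{RaSz}, and adapted to concentrating bubbles of critical wave equations by Jendrej \cite{Jen}.
Ours is a null vector field, with the weight of the $r^2$-multiplier of Dafermos and Rodnianski \cite{DaRo}.
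With this choice the quadratic form of the Jacobi operator contributes only a total derivative at leading order.
Its kernel and its negative eigenvalues therefore play no role. We obtain an estimate for compactly supported functions,
and solve the equation by duality, in the manner of H\"ormander \cite{Hor}.

\subsection{Structure of the paper}
Section~\ref{sec:approx} contains the approximate solution. The weighted energy estimate, which is the main step,
is proved in Section~\ref{sec:energy}. In Section~\ref{sec:solve} we invert the linearized operator and prove both theorems.
Appendix~\ref{sec:cauchy} recalls the local theory.

\subsection{Notation}\label{ssec:notation}
On $\bR^{1+3}$ we write
\[
  u=t+x_3,\qquad v=t-x_3,\qquad z=x_1+ix_2\in\bC=\bR^2,
\]
so that $\fm=-\vd u\,\vd v+|\vd z|^2$ and $\Box=-4\partial_u\partial_v+\Delta_z$.
The gradient for $\fm$ is denoted $\grad$. The symbols $\nabla$ and $\Delta$, without a subscript, refer to the variable $y$.
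Integrals with no measure indicated are taken with respect to $\vd t\,\vd x$.

Unless stated otherwise, implicit constants may depend on $N$, $\omega$, $k$ and the number of derivatives involved.
They never depend on the small parameters $\delta$ and $h$ introduced below.
The letter $n$ denotes a positive integer which may increase from line to line.
It depends \emph{only} on the number of derivatives involved, and in particular not on $k$.

\section{Construction of an approximate solution}\label{sec:approx}
We fix a harmonic sphere $\omega$ and an integer $k\geq2$, and we set $p:=\omega(\infty)$ and $Q(y):=\omega(y^k)$.
The map $Q:\bR^2\to N$ is harmonic. Since $\omega$ is smooth at $\infty$,
\begin{equation}\label{eq:tail}
  |\partial_y^\alpha(Q-p)|\lesssim(1+|y|)^{-k-|\alpha|}.
\end{equation}

\subsection{Formal computation}\label{ssec:formal}
This subsection is only a motivation. If $\lambda=\lambda(t,x_3)$ and $y=z/\lambda$, then
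\[
  \cT(Q(y))=-\frac{\Box\lambda}{\lambda}\,y\cdot\nabla Q
  +\frac{\fm^{-1}(\vd\lambda,\vd\lambda)}{\lambda^2}\big(2y\cdot\nabla Q+D\vd Q(y,y)\big).
\]
The first term need not be orthogonal to the Jacobi fields of $Q$. If these are not integrable,
it cannot be absorbed by modulating $Q$, so we want $\Box\lambda=0$.
For $d=2$ this forces the self-similar rate $\lambda=bt$, which does not occur at finite energy.
For $d=3$ we can take $\lambda=v+u^2$. This function is positive on the cone $|x|\leq t$ except at the vertex,
and $\fm^{-1}(\vd\lambda,\vd\lambda)=-8u$ is small near the vertex.
We will see that a small change of $\lambda$ removes the second term exactly, as long as $u|y|^2$ is small.
In the remaining region $Q-p$ is of size $u^{k/2}$.

\subsection{Coordinates adapted to the concentration}\label{ssec:coord}
In this subsection all constants are absolute. Let
\[
  \Lambda:=v+u^2,\qquad G:=u-\frac{|z|^2}{\Lambda},\qquad
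  \Omega:=\{u>0,\ \Lambda>\tfrac12u^2,\ G>0\}.
\]
On $\Omega$ we have $0<G\leq u$, and
\begin{equation}\label{eq:dG}
  \partial_uG=1+\frac{2u|z|^2}{\Lambda^2},\qquad \partial_vG=\frac{|z|^2}{\Lambda^2},\qquad
  \fm^{-1}(\vd G,\vd G)=-\frac{8u|z|^4}{\Lambda^4}.
\end{equation}
Thus $-\grad G$ is future directed and causal, and it is timelike where $z\neq0$. We will use $G$ as a time function.

Put $s:=u|z|^2/\Lambda^2$ and $b:=|z|^2/(u\Lambda)\in[0,1)$. By the implicit function theorem
there exist $s_0\in(0,\frac18]$ and a smooth function $\rho:[0,s_0]\times[0,1]\to[1,\frac54]$ such that
\[
  \rho\big(1-s\rho(2-b\rho)\big)=1,\qquad \rho=\rho(s,b).
\]
On $\Omega\cap\{s<s_0\}$ we define
\begin{gather*}
  \sigma:=u(1-b\rho),\qquad \lambda:=\Lambda/\rho,\qquad y:=z/\lambda,\\
  \eta:=|y|^2,\qquad \kappa:=u\eta=\rho^2s,\qquad A:=1-2\sigma\eta .
\end{gather*}
The equation for $\rho$ gives
\begin{equation}\label{eq:coord}
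  u=\sigma+\lambda\eta,\qquad v=\lambda-\sigma^2,\qquad z=\lambda y .
\end{equation}
Hence $(\sigma,\lambda,y)$ are coordinates on this set. The level sets of $\sigma$ lie on the light cones
issued from the points $(u,v,z)=(\sigma,-\sigma^2,0)$. We record that
\begin{equation}\label{eq:sizes}
  |\sigma|\leq u,\quad \lambda\geq\tfrac13u^2,\quad s\leq\kappa\leq 2s\leq\tfrac14,\quad
  \tfrac12\leq A\leq\tfrac32,\quad \rho-1=\eta(u+\sigma).
\end{equation}
We set $c_0:=s_0/8$, and $\kappa:=+\infty$ where $s\geq s_0$. A smooth function of $\kappa$
which is constant for $\kappa\geq4c_0$ is then smooth on $\Omega$.

Differentiating \eqref{eq:coord} we find
\begin{gather*}
  Y:=\partial_\lambda=\partial_v+y\cdot\nabla_z+\eta\,\partial_u,\qquad
  e_j:=\lambda^{-1}\partial_{y_j}=\partial_{z_j}+2y_j\partial_u,\\
  Z:=\partial_\sigma+2\sigma\partial_\lambda-\frac{2\sigma}{\lambda}\,y\cdot\nabla=A\,\partial_u .
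\end{gather*}
It follows that $\vd t\,\vd x=\frac12A\lambda^2\,\vd\sigma\,\vd\lambda\,\vd y$ and
\begin{equation}\label{eq:metric}
  \fm^{-1}(\vd f,\vd f)=-4(\partial_uf)(Yf)+\sum_j(e_jf)^2=-\frac4A(Zf)(Yf)+\frac{|\nabla f|^2}{\lambda^2}.
\end{equation}

\begin{lemma}\label{lem:coord}
On $\Omega\cap\{s<s_0\}$ there holds
\begin{gather}
  A\lambda^2\Box f=-4\lambda^2Z\partial_\lambda f-4\lambda Zf+A\Delta f-8\sigma y\cdot\nabla f,\label{eq:box}\\
  \cT(Q(y))=0,\label{eq:exact}\\
  Y\kappa=\eta^2,\qquad YG\sim u\eta^2\sim-\fm^{-1}(\vd G,\vd G).\label{eq:YG}
\end{gather}
\end{lemma}
\begin{proof}
Let $\dv$ be the coordinate divergence in $(\sigma,\lambda,y)$. By \eqref{eq:metric},
\[
  A\lambda^2\Box f=-2\partial_\lambda(\lambda^2Zf)-2\dv\big(\lambda^2(\partial_\lambda f)Z\big)+\nabla\cdot(A\nabla f).
\]
We have $\dv Z=-4\sigma/\lambda$, hence $\dv(\lambda^2Z)=0$. Also $[\partial_\lambda,Z]=2\sigma\lambda^{-2}y\cdot\nabla$
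and $\nabla A=-4\sigma y$. This gives \eqref{eq:box}.

Taking $f=y_j$ in \eqref{eq:box} we get $\Box y_j=0$, and \eqref{eq:metric} gives
$\fm^{-1}(\vd y_i,\vd y_j)=\lambda^{-2}\delta_{ij}$. Since $Q$ is harmonic, the chain rule yields \eqref{eq:exact}.

Finally $Y\kappa=\eta\,Yu=\eta^2$. From \eqref{eq:dG}, \eqref{eq:sizes} and $z/\Lambda=y/\rho$ we obtain
\[
  YG=\Big|y-\frac z\Lambda\Big|^2+2u\eta\frac{|z|^2}{\Lambda^2}
  =\frac{\eta^2}{\rho^2}\big(2u+\eta(u+\sigma)^2\big),\qquad -\fm^{-1}(\vd G,\vd G)=\frac{8u\eta^2}{\rho^4},
\]
which proves \eqref{eq:YG}.
\end{proof}

\begin{remark}[Scaling]\label{rem:scaling}
The maps $(u,v,z)\mapsto(au,a^2v,a^{3/2}z)$ preserve $\Omega$ and multiply $\fm$ by $a^3$.
The functions $u,\sigma,G$ are homogeneous of degree $1$, the functions $\Lambda,\lambda$ of degree $2$,
$y$ of degree $-\frac12$, and $\kappa,A$ of degree $0$. On the set $\{\kappa\geq c_0\}\cap\{u=1\}$ we have
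\[
  \tfrac12\leq\Lambda\leq 2/c_0,\qquad \tfrac12c_0\Lambda^2\leq|z|^2\leq\Lambda .
\]
Its closure is therefore compact and does not meet $\{z=0\}$. Pointwise bounds on $\{\kappa\geq c_0\}$
thus follow from homogeneity and compactness, and we will say that they hold \emph{by scaling}.
In that region we measure derivatives by
\[
  |Dw|_*^2:=|uD_uw|^2+|u^2D_vw|^2+|u^{3/2}D_zw|^2 .
\]
\end{remark}

\subsection{Bounds on the error of the ansatz}
Let $\cC:=\{|x|\leq t\leq1\}$. On $\cC$ we have $|z|^2\leq uv$ and $\Lambda\leq6$, hence
\begin{equation}\label{eq:Gcone}
  G\geq u^3/\Lambda\geq u^3/6\qquad\text{on }\cC\setminus\{0\}.
\end{equation}
Let $\delta$ be a small negative power of $2$, which will be chosen last. We work in the bounded open set
\[
  \cO:=\Omega\cap\{t<2,\ u^3<7G,\ G<8\delta\}.
\]
Fix a smooth function $\zeta_0$ of $\kappa$, with values in $[0,1]$, equal to $1$ for $\kappa\leq3c_0$ and to $0$ for $\kappa\geq4c_0$.
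Let $\pi$ be the nearest point projection onto $N$. We define the \emph{approximate solution} and its error by
\[
  \Phi:=\pi\big(p+\zeta_0\cdot(Q(y)-p)\big),\qquad \psi:=\cT(\Phi).
\]

\begin{lemma}\label{lem:ansatz}
If $\delta$ is small enough, then $\Phi$ is well defined on $\cO$, it equals $Q(y)$ for $\kappa\leq3c_0$, and
\begin{gather}
  |\partial\Phi|_*\lesssim u^{k/2}\qquad\text{for }\kappa\geq c_0,\label{eq:far}\\
  |\partial^\alpha G|+|\partial^\alpha\Phi|\lesssim G^{-n},\qquad|\partial^\alpha\psi|\lesssim G^{k/6-n}.\label{eq:error}
\end{gather}
Moreover, $\Phi$ extends to a smooth map on $\cC\cap\{0<t\leq\delta\}$, on which $|\Phi-Q(z/\Lambda)|\lesssim t$.
\end{lemma}
\begin{proof}
On $\cO$ we have $G\leq u\lesssim G^{1/3}\lesssim\delta^{1/3}$. For $c_0\leq\kappa\leq4c_0$ we have $|y|\sim u^{-1/2}$.
By \eqref{eq:tail} and scaling, $Q(y)-p$ is $O(u^{k/2})$ there, and remains so after applying any number of the fields
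$u\partial_u$, $u^2\partial_v$, $u^{3/2}\partial_z$. So $\Phi$ is well defined and \eqref{eq:far} holds.
By \eqref{eq:exact}, $\psi$ is supported in $\{3c_0\leq\kappa\leq4c_0\}$, and
$|\partial^\alpha\psi|\lesssim u^{k/2}u^{-4-2|\alpha|}\lesssim G^{k/6-n}$.

The functions $G$, $s$, $b$ and $z/\Lambda$ are polynomials in $u,v,z,u^{-1},\Lambda^{-1}$, and $\Lambda\geq\frac12G^2$.
All the derivatives of $\rho$ and $Q$ are bounded. This gives the first bound in \eqref{eq:error}.

By \eqref{eq:Gcone}, a point of $\cC\cap\{0<t\leq\delta\}$ lies in $\cO$ unless $u=0$, in which case $z=0$ and $v>0$.
Near such a point $s\leq u^2/\Lambda$ is small, so $\Phi=Q(z/(v+\sigma^2))$. Here $\sigma$ is the unique small root of
$(u-\sigma)(v+\sigma^2)=|z|^2$, which is a smooth function by the implicit function theorem.

For $\kappa\leq3c_0$, \eqref{eq:tail} and \eqref{eq:sizes} give
$|Q(y)-Q(y/\rho)|\lesssim u|y|^3(1+|y|)^{-k-1}\lesssim u$.
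For $\kappa\geq3c_0$ we have $|z/\Lambda|^2\geq c_0/u$, so both $\Phi$ and $Q(z/\Lambda)$ equal $p+O(u^{k/2})$.
Since $u\leq2t$, the last claim follows.
\end{proof}

\section{Energy estimates for the linearized operator}\label{sec:energy}
\subsection{Set-up}
Let $\Pi$ be the orthogonal projection of $\bR^M$ onto $T_\Phi N$. For $w:\cO\to\bR^M$ we set
\begin{gather*}
  D_\alpha w:=\Pi\partial_\alpha(\Pi w)+\Pi^\perp\partial_\alpha(\Pi^\perp w),\qquad
  \cR w:=\Rm(\Pi w,\partial^\alpha\Phi)\partial_\alpha\Phi,\\
  Pw:=D^\alpha D_\alpha w+\cR w,
\end{gather*}
where $\Rm$ is the curvature tensor of $N$. The connection $D$ is metric. It is the pull-back by $\Phi$ of a connection over $N$,
so its curvature is bilinear in $\partial\Phi$. The operator $P$ is formally self-adjoint and commutes with $\Pi$.
On sections of $\Phi^*TN$ it is the linearization of $\cT$ at $\Phi$.

The goal of this section is the following estimate. It is essential that $\gamma$ does not depend on $k$.

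\begin{proposition}\label{prop:carleman}
There exist an absolute constant $\gamma\geq1$ and a constant $\varepsilon=\varepsilon(N,\omega,k)>0$ with the following property.
Let $w\in C_0^\infty(\cO;\bR^M)$ and let $\varpi=\varpi(G)$ be a smooth positive function of $G$ such that
\begin{equation}\label{eq:weight}
  \gamma\leq\frac{G\varpi'}{\varpi}\leq\frac\varepsilon u\qquad\text{on }\supp w.
\end{equation}
Then $\int\varpi|w|^2\lesssim\int\varpi|Pw|^2$.
\end{proposition}

We will use two integral identities. The first is the usual one. Let
\[
  \bT_{\alpha\beta}:=\la D_\alpha w,D_\beta w\ra-\tfrac12\fm_{\alpha\beta}\la D^\iota w,D_\iota w\ra .
\]
For a vector field $X$ and a function $\mu$, integrating $\partial^\alpha(\mu\bT_{\alpha\beta}X^\beta)$ gives
\begin{equation}\label{eq:energy}
  \int\bT(X,-\grad\mu)=\int\mu\Big(\la Pw-\cR w,D_Xw\ra+X^\beta\la D^\alpha w,[D_\alpha,D_\beta]w\ra
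  +\bT_{\alpha\beta}\partial^\alpha X^\beta\Big).
\end{equation}
Recall that $\bT(X,X')\geq0$ if $X$ and $X'$ are future directed and causal,
and that this form is positive definite in $Dw$ if both are timelike.

\subsection{The energy-virial identity along the light rays}
For $\kappa\leq3c_0$ the projection $\Pi$ depends only on $y$. Hence $D_\sigma=\partial_\sigma$, $D_\lambda=\partial_\lambda$,
and these commute with the covariant $y$-derivatives. When acting on $w$, the symbols $\nabla$, $\Delta$ and $Z$
are from now on understood covariantly. By \eqref{eq:metric} and \eqref{eq:tail},
\begin{equation}\label{eq:V}
  \cR=\lambda^{-2}V(y),\qquad V(y)w:=\sum_j\Rm(\Pi w,\partial_jQ)\partial_jQ,\qquad |V(y)|\lesssim(1+\eta)^{-k-1}.
\end{equation}
The matrix $V$ is symmetric. Put $W:=\lambda w$ and $W_\lambda:=\partial_\lambda W$. For a function $\mu$ define
\[
  q[\mu]:=2A\lambda^2(Z\mu)|W_\lambda|^2-A^2\la\nabla\mu\cdot\nabla W,W_\lambda\ra+\tfrac12A^2(Y\mu)|\nabla W|^2 .
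\]

\begin{lemma}\label{lem:identity}
If $\mu$ is smooth and supported in $\{\kappa\leq3c_0\}$, and $w\in C_0^\infty(\cO;\bR^M)$, then
\begin{equation}\label{eq:identity}
\begin{aligned}
  \int q[\mu]\,\vd\sigma\,\vd\lambda\,\vd y=\int\Big(&\mu A^2\lambda^3\la Pw,W_\lambda\ra
  +\mu\Big(4\eta-\frac{8\sigma}\lambda\Big)\lambda^2|W_\lambda|^2\\
  &+8\sigma A\mu\la W,W_\lambda\ra+\tfrac12A^2(Y\mu)\la VW,W\ra\Big)\,\vd\sigma\,\vd\lambda\,\vd y .
\end{aligned}
\end{equation}
Moreover, with absolute constants,
\begin{equation}\label{eq:coer}
  q[G]\gtrsim\lambda^2|W_\lambda|^2\ \text{ for }\kappa\leq3c_0,\qquad
  q[G]\gtrsim u^{-1}|\nabla W|^2\ \text{ for }c_0\leq\kappa\leq3c_0.
\end{equation}
\end{lemma}
\begin{proof}
The derivation of \eqref{eq:box} never exchanges two $y$-derivatives, so the formula holds for $D^\alpha D_\alpha$ as well.
We have $ZW_\lambda=Zw+2\sigma\partial_\lambda w+\lambda Z\partial_\lambda w$ and
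$\nabla\cdot(A^2\nabla W)=A(A\Delta W-8\sigma y\cdot\nabla W)$. Therefore
\[
  A^2\lambda^3Pw=-4A\lambda^2ZW_\lambda+8\sigma A\lambda W_\lambda-8\sigma AW+\nabla\cdot(A^2\nabla W)+A^2VW .
\]
We take the scalar product with $\mu W_\lambda$ and integrate with respect to $\vd\sigma\,\vd\lambda\,\vd y$.
Since $\dv(\lambda^2Z)=0$ and $ZA=-2\eta+8\sigma^2\eta/\lambda$, the first two terms give the integrand
\[
  \big(2\lambda^2Z(A\mu)+8\sigma A\lambda\mu\big)|W_\lambda|^2
  =2A\lambda^2(Z\mu)|W_\lambda|^2+\mu\Big(\frac{8\sigma}\lambda-4\eta\Big)\lambda^2|W_\lambda|^2 .
\]
We keep the third term as it is. Neither $A$ nor $V$ depends on $\lambda$, so the last two terms give
\[
  -A^2\la\nabla\mu\cdot\nabla W,W_\lambda\ra+\tfrac12A^2(Y\mu)\big(|\nabla W|^2-\la VW,W\ra\big).
\]
This proves \eqref{eq:identity}. For $y\neq0$ we complete the square and use \eqref{eq:metric}:
\[
  q[G]=\frac{A^2\,YG}2\Big|\nabla W-\frac{\nabla G}{YG}W_\lambda\Big|^2
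  +\frac{-\fm^{-1}(\vd G,\vd G)}{2\,YG}A^2\lambda^2|W_\lambda|^2 .
\]
The first bound in \eqref{eq:coer} follows from \eqref{eq:YG}, and extends to $y=0$ by continuity.
The form $q[G]$ is positive definite in $(W_\lambda,\nabla W)$ for $y\neq0$, so the second bound holds by scaling.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:carleman}}
In this proof the implicit constants are \emph{absolute}, and $C_k$ denotes constants which depend on $N$, $\omega$ and $k$.
Set $\nu:=\varpi/G$. On $\supp w$, assumption \eqref{eq:weight} and $G\leq u$ imply
\begin{equation}\label{eq:nu}
  \varpi'\geq\gamma\nu,\qquad \varpi/u\leq\nu,\qquad u\varpi'\leq\varepsilon\nu,\qquad u\leq\varepsilon,\qquad \nu'\geq0 .
\end{equation}
Let $\cA:=\{c_0\leq\kappa\leq2c_0\}$ and $\cB:=\{2c_0\leq\kappa\leq3c_0\}$. Fix smooth monotone functions $\zeta_1,\zeta_2$
of $\kappa$ such that
\[
  \zeta_1=1\text{ for }\kappa\leq2c_0,\quad\zeta_1=0\text{ for }\kappa\geq3c_0,\qquad
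  \zeta_2=0\text{ for }\kappa\leq c_0,\quad\zeta_2=1\text{ for }\kappa\geq2c_0 .
\]
Note that $\zeta_1=1$ on $\cA$ and $\zeta_2=1$ on $\cB$. We define
\begin{gather*}
  I_1:=\int\nu\zeta_1|W_\lambda|^2,\qquad I_2:=\int\nu\zeta_1|w|^2,\qquad I_3:=\int_\cA\nu u^{-1}|\nabla w|^2,\\
  I_4:=\int\nu\zeta_2^2|Dw|_*^2,\qquad I_5:=\int\nu\zeta_2^2|w|^2,\qquad I:=I_1+\dots+I_5,\qquad E:=\int\varpi|Pw|^2 .
\end{gather*}
We will use that $\vd\sigma\,\vd\lambda\,\vd y\sim\lambda^{-2}\,\vd t\,\vd x$, and that $u$, $G$ and $\Lambda$ are bounded on $\cO$.

\medskip\noindent\textbf{Step 1} (Hardy inequalities).
We integrate $\partial_\lambda(\lambda\nu\zeta_1|W|^2)$ with respect to $\vd\sigma\,\vd\lambda\,\vd y$.
We have $Y\nu=\nu'\,YG\geq0$. The function $\lambda Y\zeta_1$ is supported in $\cB$ and bounded by scaling. Hence
$I_2\lesssim\sqrt{I_1I_2}+I_5$, so
\begin{equation}\label{eq:step1a}
  I_2\lesssim I_1+I_5 .
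\end{equation}
Next we integrate $\partial_u(\varpi\zeta_2^2|w|^2)$ with respect to $\vd t\,\vd x$.
We have $\partial_uG\geq1$, and $u\partial_u\zeta_2$ is bounded and supported in $\cA$. By \eqref{eq:nu},
\begin{equation}\label{eq:step1b}
  \gamma I_5\leq\int\varpi'\zeta_2^2|w|^2\lesssim\int_\cA\frac\varpi u|w|^2+\int\frac\varpi u\zeta_2^2|w||Dw|_*\lesssim I .
\end{equation}

\medskip\noindent\textbf{Step 2} (The null multiplier).
We apply \eqref{eq:identity} with $\mu=\varpi\zeta_1$, for which $q[\mu]=\varpi'\zeta_1q[G]+\varpi q[\zeta_1]$.
By \eqref{eq:coer} and \eqref{eq:nu}, the integral of the first term is $\gtrsim\gamma(I_1+I_3)$.
The second term is supported in $\cB$, where $|q[\zeta_1]|\lesssim u^{-1}\lambda^2(|Dw|_*^2+|w|^2)$ by scaling.
Its integral is therefore $O(I_4+I_5)$.

Consider the right hand side of \eqref{eq:identity}. The term containing $Pw$ is $O(\sqrt{EI_1})$.
By \eqref{eq:sizes} we have $\eta+|\sigma|/\lambda\lesssim u^{-1}$, so the next two terms are $O(I_1+I_2)$.
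For the last term, \eqref{eq:YG}, \eqref{eq:V} and scaling give
\[
  YG\cdot|V|\leq C_ku,\qquad |Y\zeta_1|\cdot|V|\leq C_ku^{k-1}.
\]
By \eqref{eq:nu} this implies $|Y\mu||V|\leq C_k\varepsilon\nu$. Since $\zeta_1+\zeta_2^2\geq1$,
the last term is bounded by $C_k\varepsilon(I_2+I_5)$. Choosing $\varepsilon$ so that $C_k\varepsilon\leq1$, we obtain
\begin{equation}\label{eq:step2}
  \gamma(I_1+I_3)\lesssim I+\sqrt{EI}.
\end{equation}

\medskip\noindent\textbf{Step 3} (A timelike multiplier away from the bubble).
We apply \eqref{eq:energy} with $X=u^3\partial_u+u^4\partial_v$ and $\mu=\varpi\zeta_2^2$.
On $\{\kappa\geq c_0\}$ both $X$ and $-\grad G$ are future directed and timelike, so
$\bT(X,-\grad G)\gtrsim|Dw|_*^2$ by scaling. The corresponding term is $\gtrsim\gamma I_4$.

The remaining part of the left hand side is $\int2\varpi\zeta_2\zeta_2'\,\bT(X,-\grad\kappa)$, where $\zeta_2'\geq0$ is supported in $\cA$.
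By \eqref{eq:metric} and \eqref{eq:YG},
\[
  -\grad\kappa=2\eta^2\partial_u+2(\partial_u\kappa)Y-\sum_j(e_j\kappa)e_j .
\]
The first summand has a good sign, because $\bT(X,\partial_u)\geq0$. By \eqref{eq:metric}, every term of
$\bT(X,Y)$ and of $\bT(X,e_j)$ contains a factor $D_Yw$ or $D_{e_i}w$. Thus, by scaling,
\[
  -\bT(X,-\grad\kappa)\lesssim u^{-1}|Dw|_*\big(|\lambda D_Yw|+u^{-1/2}|\nabla w|\big)\qquad\text{on }\cA .
\]
Since $\lambda D_Yw=W_\lambda-w$, this part is bounded below by $-C\sqrt{I_4(I_1+I_2+I_3)}$, with $C$ absolute.

By scaling and \eqref{eq:far}, the integrand on the right hand side of \eqref{eq:energy} is bounded by a constant times
\[
  \varpi\zeta_2^2\Big(u^2|Pw||Dw|_*+C_ku^{k-1}|w||Dw|_*+u^{-1}|Dw|_*^2\Big).
\]
Decreasing $\varepsilon$, we can assume that $C_ku^k\leq1$ on $\supp w$. We conclude that
\begin{equation}\label{eq:step3}
  \gamma I_4\lesssim I+\sqrt{EI}.
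\end{equation}

\medskip\noindent\textbf{Step 4} (Conclusion).
Estimates \eqref{eq:step1a}--\eqref{eq:step3} give $\gamma I\leq C(I+\sqrt{EI})$, with an absolute constant $C\geq1$.
Taking $\gamma:=2C$ we get $I\leq E$. Finally $\int\varpi|w|^2\lesssim I_2+I_5\leq E$. \qed

\section{Construction of the exact solution}\label{sec:solve}
We fix an even integer $r\geq4$, on which the exponents $n$ are allowed to depend.
The letter $h$ denotes a power of $2$ with $h\leq\delta$.
Choose $\chi\in C_0^\infty((\frac12,2))$ such that $\sum_{j\in\mathbb Z}\chi(2^j\,\cdot)=1$ on $(0,+\infty)$,
and set $\chi_h:=\chi(G/h)$. Then $\sum_{h\leq\delta}\chi_h=1$ for $0<G\leq\delta$.

\subsection{Inverting the linearized operator}
Let $\mathcal H_h$ be the space of those $F\in H^{r-1}(\cC;\bR^M)$ which are supported in $\{\frac h2\leq G\leq2h\}$
and satisfy $\Pi F=F$. We denote $\cK_h:=\cC\cap\{\frac h8\leq G\leq4\delta\}$.

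\begin{proposition}\label{prop:inverse}
If $\delta$ is small enough, then for every $h\leq\delta$ there exist linear operators
$S_h:\mathcal H_h\to H^r(\cC)$ and $R_h:\mathcal H_h\to H^{r-1}(\cC)$ with values in sections of $\Phi^*TN$, such that
$S_hF$ is supported in $\cK_h$, $R_hF$ is supported in $\{\frac h8\leq G\leq\frac h4\}$, and
\begin{gather}
  PS_hF=F+R_hF\qquad\text{on }\cC\cap\{0<G<2\delta\},\label{eq:PS}\\
  \|S_hF\|_{H^r}\lesssim h^{-n}\|F\|_{H^{r-1}},\qquad
  \sup_{h'}\|\chi_{h'}R_hF\|_{H^{r-1}}\lesssim h\|F\|_{H^{r-1}}.\label{eq:SR}
\end{gather}
\end{proposition}
\begin{proof}
Let $L\geq1$ be a parameter, which will depend only on $r$. We set
\[
  \beta:=G^{\gamma/2}\exp\Big(-\frac{Lh|\log h|}{G}\Big),\qquad P_h:=\beta P\beta^{-1},\qquad
  \cO_h:=\cO\cap\{G>h/16\}.
\]
We take $\delta$ so small that $Lh|\log h|\leq1$. By \eqref{eq:error}, $P_h=\Box+B^\alpha\partial_\alpha+B$,
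where the coefficients and their derivatives are $O(h^{-n})$ on $\cO_h$. Until the end of Step 3, $n$ is independent of $L$.

\medskip\noindent\textbf{Step 1} (An estimate in $H^1$). We claim that
\begin{equation}\label{eq:H1}
  \|g\|_{H^1}\lesssim h^{-n}\|P_hg\|_{L^2}\qquad\text{for }g\in C_0^\infty(\cO_h).
\end{equation}
Let $\varpi:=\beta^2$ and $w:=g/\beta$. Then $G\varpi'/\varpi=\gamma+2Lh|\log h|/G$. Since $u\lesssim G^{1/3}$, on $\cO_h$ we have
\[
  uG\varpi'/\varpi\lesssim\delta^{1/3}+Lh^{1/3}|\log h| .
\]
So \eqref{eq:weight} holds if $\delta$ is small, and Proposition~\ref{prop:carleman} gives $\|\beta w\|_{L^2}\lesssim\|\beta Pw\|_{L^2}$.

Now use \eqref{eq:energy} with $X=\partial_t$ and $\mu=\varpi e^t$. As $-\grad G$ is future directed and causal,
$\bT(X,-\grad\mu)\geq\frac12\mu|Dw|^2$, where $|Dw|$ is the Euclidean norm.
The integrand on the right hand side is $\lesssim\mu(|Pw|+h^{-n}|w|)|Dw|$.
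Thus $\|\beta Dw\|_{L^2}\lesssim h^{-n}\|\beta Pw\|_{L^2}$, and \eqref{eq:H1} follows.

\medskip\noindent\textbf{Step 2} (Negative Sobolev norms).
By \eqref{eq:Gcone}, each of the inequalities defining $\cO_h$ holds on $\cK_h$ with a margin $\gtrsim h^2$.
So $\cO_h$ contains the $h^n$-neighborhood of $\cK_h$, for some $n$.
We can therefore choose an open set $\cU\supset\cK_h$ and functions $\theta_1,\theta_2,\theta_3\in C_0^\infty(\cO_h)$
with derivatives $O(h^{-n})$, such that $\theta_1=1$ on $\cU$ and $\theta_{j+1}=1$ near $\supp\theta_j$. We claim that
\begin{equation}\label{eq:negative}
  \|f\|_{H^{1-r}(\bR^4)}\lesssim h^{-n}\|P_hf\|_{H^{-r}(\bR^4)}\qquad\text{for }f\in C_0^\infty(\cU).
\end{equation}
Let $\widetilde P:=\Box+\theta_3(B^\alpha\partial_\alpha+B)$, an operator on $\bR^4$.
For $0<\tau\leq1$ consider the differential operator $J:=(1-\tau^2\partial_t^2-\tau^2\Delta_x)^{r/2}$, and let $g:=J^{-1}f$.

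If $a$ is a smooth function, then $[J,a]=\sum_{|\alpha|<r}(\tau\partial)^\alpha\circ a_\alpha$, where each $a_\alpha$
is a linear combination of the $\tau^{|\alpha'|}\partial^{\alpha'}a$ with $1\leq|\alpha'|\leq r$.
Hence $J^{-1}[J,a]$ has norm $\lesssim\tau\|a\|_{C^{r+1}}$ on $L^2$ and on $H^1$.
Since $J$ commutes with $\Box$ and $(1-\theta_1)f=0$, we have
\[
  \widetilde Pg=J^{-1}P_hf+J^{-1}[J,\widetilde P]g,\qquad (1-\theta_1)g=-J^{-1}[J,\theta_1]g .
\]
Therefore
\[
  \|\widetilde Pg\|_{L^2}+\|(1-\theta_1)g\|_{H^1}\lesssim\|J^{-1}P_hf\|_{L^2}+\tau h^{-n}\|g\|_{H^1}.
\]
Next, $P_h(\theta_2g)=\theta_2\widetilde Pg+[\widetilde P,\theta_2](1-\theta_1)g$ and
$g=\theta_2g+(1-\theta_2)(1-\theta_1)g$. Applying \eqref{eq:H1} to $\theta_2g$ we obtain
\[
  \|g\|_{H^1}\lesssim h^{-n}\|J^{-1}P_hf\|_{L^2}+\tau h^{-n}\|g\|_{H^1},
\]
with $n$ independent of $\tau$. Take $\tau:=h^{n+1}$. For small $\delta$ the last term is absorbed.
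Since $\|f\|_{H^{1-r}}\lesssim\|g\|_{H^1}$ and $\|J^{-1}P_hf\|_{L^2}\leq\tau^{-r}\|P_hf\|_{H^{-r}}$, we get \eqref{eq:negative}.

\medskip\noindent\textbf{Step 3} (Duality).
Let $F\in\mathcal H_h$. The set $\cC$ is a fixed convex body, so there is a bounded linear extension operator
$H^{r-1}(\cC)\to H^{r-1}(\bR^4)$, see \cite[Chapter VI]{Stein}. Let $\widetilde F$ be the extension of $F/\beta$.
On $\supp F$ we have $\beta^{-1}\lesssim h^{-\gamma/2-2L}$, so
$\|\widetilde F\|_{H^{r-1}}\lesssim h^{-n-2L}\|F\|_{H^{r-1}}$.

By \eqref{eq:negative}, the linear form $P_hf\mapsto\int\la\widetilde F,f\ra$ is well defined and bounded
on the subspace $P_hC_0^\infty(\cU)$ of $H^{-r}(\bR^4)$. We extend it to the closure by continuity,
and by zero on the orthogonal complement. It is then represented by a function $\xi\in H^r(\bR^4)$,
which depends linearly on $F$ and satisfies
\[
  \beta^{-1}P(\beta\xi)=\widetilde F\ \text{ on }\cU,\qquad\|\xi\|_{H^r}\lesssim h^{-n-2L}\|F\|_{H^{r-1}}.
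\]
Here we used that $P$ is formally self-adjoint. In particular $P(\beta\xi)=F$ on $\cK_h$.

Let $\vartheta$ be a smooth function equal to $0$ on $(-\infty,\frac18]$ and to $1$ on $[\frac14,+\infty)$. We define
\[
  S_hF:=\vartheta\Big(\frac Gh\Big)\Big(1-\vartheta\Big(\frac G{16\delta}\Big)\Big)\Pi(\beta\xi),\qquad
  R_hF:=\Pi\Big[P,\vartheta\Big(\frac Gh\Big)\Big](\beta\xi).
\]
The support properties are clear. Identity \eqref{eq:PS} holds because $P$ commutes with $\Pi$ and $\vartheta(G/h)=1$ on $\supp F$.
We have $\beta\leq1$ on $\cK_h$, $\beta\leq h^{4L}$ for $G\leq\frac h4$, and $|\partial^\alpha\beta|\lesssim h^{-n}\beta$. Hence
\[
  \|S_hF\|_{H^r}\lesssim h^{-n-2L}\|F\|_{H^{r-1}},\qquad
  \|\chi_{h'}R_hF\|_{H^{r-1}}\lesssim h^{-n+2L}\|F\|_{H^{r-1}},
\]
where only $h'\sim h$ has to be considered. The exponent $n$ does not depend on $L$. Taking $L:=n$ we obtain \eqref{eq:SR}.
\end{proof}

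\subsection{The nonlinear problem}
\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Let $r\geq\ell+3$ be even, so that $H^r(\cC)\subset C^\ell(\cC)$.

\medskip\noindent\textbf{Step 1} (The equation for the correction).
We look for $\phi=\exp_\Phi w$, where $w$ is a small section of $\Phi^*TN$.
By the chain rule, second derivatives of $w$ enter $\cT(\phi)$ only through $(\vd\exp_\Phi)_wD^\alpha D_\alpha w$,
and those of $\Phi$ only through $\psi$. The map $(\vd\exp_\Phi)_w$ agrees with parallel transport up to $O(|w|^2)$,
and the covariant linearization of $\cT$ is $P$. Hence
\begin{equation}\label{eq:nonlin}
  \cT(\phi)=(\vd\exp_\Phi)_w\big(\psi+Pw+\cN(w)\big).
\end{equation}
Here $\cN(w)$ is a section of $\Phi^*TN$. It is a polynomial in $(\partial\Phi,\psi,Dw)$ whose coefficients are smooth functions
of $(\Phi,w)$, and it vanishes to second order at $(w,Dw)=0$.
Since $r-1>2$, the space $H^{r-1}(\cC)$ is an algebra stable under smooth compositions.
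Using \eqref{eq:error} we obtain, for $w$ and $w'$ small in $H^r(\cC)$,
\begin{equation}\label{eq:quad}
\begin{gathered}
  \|\chi_h(\cN(w)-\cN(w'))\|_{H^{r-1}}\lesssim h^{-n}(\|w\|_{H^r}+\|w'\|_{H^r})\|w-w'\|_{H^r},\\
  \|\chi_h\psi\|_{H^{r-1}}\lesssim h^{k/6-n}.
\end{gathered}
\end{equation}

We now fix $n$ so that \eqref{eq:SR} and \eqref{eq:quad} hold. It depends only on $r$. We set
\[
  K:=3n+1,\qquad k_0:=6(K+n+1),
\]
and we assume that $k\geq k_0$. Only $\delta$ remains to be chosen.

\medskip\noindent\textbf{Step 2} (Fixed point).
Consider the Banach space of sequences $F=(F_h)_{h\leq\delta}$, with $F_h\in\mathcal H_h$ and
$\|F\|:=\sup_hh^{-K}\|F_h\|_{H^{r-1}}<+\infty$. To such a sequence we associate
\[
  w:=\sum_{h\leq\delta}S_hF_h,\qquad w^{(h)}:=\sum_{h'\leq\min(8h,\delta)}S_{h'}F_{h'} .
\]
By \eqref{eq:SR} these series converge in $H^r(\cC)$. By the support property of $S_h$,
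\begin{equation}\label{eq:wh}
  w=w^{(h)}\ \text{ on }\{G<2h\},\qquad\|w^{(h)}\|_{H^r}\lesssim h^{K-n}\|F\| .
\end{equation}
On the closed unit ball we define
\[
  (\Psi F)_h:=-\chi_h\Big(\psi+\cN(w)+\sum_{h'\leq\delta}R_{h'}F_{h'}\Big).
\]
We can replace $w$ by $w^{(h)}$ in this formula, and only the terms with $2h<h'<16h$ contribute to the sum.
From \eqref{eq:SR}, \eqref{eq:quad} and \eqref{eq:wh} we get
\begin{gather*}
  \|(\Psi F)_h\|_{H^{r-1}}\lesssim h^{k/6-n}+h^{2K-3n}+h^{K+1}\lesssim h^{K+1},\\
  \|(\Psi F-\Psi F')_h\|_{H^{r-1}}\lesssim h^{K+1}\|F-F'\| .
\end{gather*}
The constants do not depend on $\delta$. Thus for small $\delta$ the map $\Psi$ is a contraction of the unit ball.
Let $F$ be its fixed point. Summing over $h$ and using \eqref{eq:PS}, we find
\[
  Pw=\sum_{h\leq\delta}(F_h+R_hF_h)=-\psi-\cN(w)\qquad\text{on }\cC\cap\{0<G\leq\delta\}.
\]

\medskip\noindent\textbf{Step 3} (Conclusion).
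Let $t_0:=\delta/2$, so that $G\leq u\leq\delta$ on $\cC\cap\{0<t\leq t_0\}$.
We have $w\in C^\ell(\cC)$, and \eqref{eq:wh} with the Sobolev embedding gives $|w|\lesssim G^{K-n}\lesssim t$.
By Lemma~\ref{lem:ansatz}, the map $\phi=\exp_\Phi w$ is of class $C^\ell$ on $\cC\cap\{0<t\leq t_0\}$ and satisfies \eqref{eq:profile}.
By \eqref{eq:nonlin} it is a wave map on the dense subset where $G>0$, hence everywhere by continuity.
\end{proof}

\subsection{Passing to the Cauchy problem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi$ be given by Theorem~\ref{thm:cone}. We extend $(\phi(t_0),-\partial_t\phi(t_0))$ to a pair
$(f_0,f_1)\in C^\ell\times C^{\ell-1}$ on a ball of $\bR^3$ of radius $t_1>t_0$, with $f_0\in N$ and $f_1\in T_{f_0}N$.
For $t_1$ close to $t_0$, this is done by extending in $\bR^M$ and projecting.

We localize as in \cite{Col}. Let $\theta\in C_0^\infty(\bR^d;[0,1])$ be supported in $\{|x|<t_1\}$ and equal to $1$ for $|x|\leq t_0$.
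Put $j(x):=\theta(x)(x_1,x_2,x_3)$ and
\[
  (\phi_0,\phi_1):=(f_0\circ j,\ \theta\cdot f_1\circ j).
\]
These data are localized and of class $C^\ell\times C^{\ell-1}$.

Suppose that the corresponding solution has $T_+>t_0$. By Proposition~\ref{prop:cauchy} it is continuous at the point $(t_0,0)$,
and it equals $\phi(t_0-t,x_1,x_2,x_3)$ for $|x|\leq t_0-t$, $0\leq t<t_0$.
Hence $\phi$ has a limit at the vertex of the cone. But \eqref{eq:profile} gives $\phi(t,5t^2y,t-t^2)\to\omega(y^k)$
for every $y\in\bC$, and $\omega$ is not constant. This contradiction shows that $T_+\leq t_0$.
\end{proof}

\appendix
\section{Cauchy theory}\label{sec:cauchy}
In the ambient space $\bR^M$, equation \eqref{eq:wm} is a semilinear wave system whose nonlinearity is smooth in $\phi$
and quadratic in $\partial\phi$. We use the following classical facts, which follow from the energy method; see \cite{ShSt}.

\begin{proposition}\label{prop:cauchy}
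Let $\ell>\frac d2+1$ be an integer. Let $(\phi_0,\phi_1)$ be localized data, with $\phi_0=p_0$ outside a compact set
and $(\phi_0-p_0,\phi_1)\in H^\ell\times H^{\ell-1}$. Then \eqref{eq:wm} has a unique maximal solution with
\[
  (\phi-p_0,\partial_t\phi)\in C([0,T_+);H^\ell\times H^{\ell-1}).
\]
If $t'<\min(t_0,T_+)$, then on the truncated cone $\{0\leq t\leq t',\ |x|\leq t_0-t\}$ this solution coincides with
any wave map of class $C^2$ which has the same data on $\{|x|\leq t_0\}$.
\end{proposition}

\end{document}
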